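\documentclass{amsart}
\usepackage{amssymb,enumerate}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bD}{\mathbb{D}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fA}{\mathfrak{A}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\hDT}{\widehat{DT}}
\DeclareMathOperator{\Coh}{Coh}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
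\DeclareMathOperator{\ext}{ext}
\DeclareMathOperator{\ch}{ch}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem*{maintheorem}{Main Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\title{Donaldson-Thomas Theory and Crepant Resolutions in Every Rank}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a Donaldson-Thomas correspondence between any Calabi-Yau $3$-orbifold and any of its projective crepant resolutions. For projective orbifolds with $H^1(\cO)=0$ it holds in every positive rank and for refined invariants. In rank one it holds for all quasi-projective orbifolds.
\end{abstract}

\maketitle

\section{Introduction}

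\subsection{Summary of results}

A Calabi-Yau orbifold $\cZ$ and a crepant resolution $\pi:W\to Z$ of its coarse space are expected to have equivalent enumerative theories. For Donaldson-Thomas (DT) invariants, Bryan--Cadman--Young gave this expectation the following form.

\begin{conjecture}[\cite{BCY} Conjecture 1]\label{conj:crc}
If $\cZ$ is a hard-Lefschetz Calabi-Yau $3$-orbifold and $W$ is its McKay resolution, then
\[
DT_{mr}(\cZ)=\frac{DT(W)}{DT_{exc}(W)}.
\]
Here $DT_{mr}$ is the reduced potential in multi-regular classes, $DT_{exc}$ counts the subschemes contracted by $\pi$, and the variables are matched by the McKay equivalence.
\end{conjecture}

Ross \cite{Ro} proved this for toric orbifolds with transverse $A$-singularities. Beentjes--Calabrese--Rennemo \cite{BCR} showed that it must be read as an identity of rational functions, and proved it for projective orbifolds with $H^1(\cO)=0$.

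The conjecture restricts the orbifold, the resolution, the curve class and the rank, and it concerns only numerical invariants. We remove these restrictions.

\begin{maintheorem}[Theorem \ref{thm:main}]
Let $\cZ$ be any Calabi-Yau $3$-orbifold and $\pi:W\to Z$ any projective crepant resolution. There are changes of variables $\sigma_\cZ,\sigma_W$ and a series $P$ of rational functions, one for each curve class, such that
\[
\hDT(\cZ)=\sigma_\cZ(P)\qquad\text{and}\qquad\hDT(W)=\sigma_W(P).
\]
This holds for each of the following potentials $\hDT$:
\begin{enumerate}[(I)]
\item the rank one potential, for quasi-projective $\cZ$;
\item the potential of slope stable sheaves of any positive rank, for projective $\cZ$ with $H^1(\cO)=0$;
\item the Hodge-theoretic potential of slope semistable sheaves of any positive rank, for the same $\cZ$ as in (II).
\end{enumerate}
The changes of variables are invertible, do not depend on the rank, and are built from objects supported over points of $Z$.
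\end{maintheorem}

On $W$, the determinant of the sheaves is fixed only modulo compact exceptional divisors. This accounts for the classes which are not multi-regular. Case (I) gives Conjecture \ref{conj:crc} for all quasi-projective orbifolds (Corollary \ref{cor:hl}), and so contains the crepant resolution theorems of \cite{Ro} and \cite{BCR}.

In general $\sigma_\cZ$ and $\sigma_W$ are not monomial. They are given by a formula in the DT invariants of three categories of sheaves, and for toric orbifolds by curve counts alone (Corollary \ref{cor:explicit}). We do not treat non-projective resolutions, or higher rank and refined invariants of non-compact orbifolds.

The proof has three steps. First we construct a McKay equivalence for $W$, by extending the tautological bundle across the worst fibers so that $H\cdot\ch_2$ is maximal for an ample $H$. Next we change stability along the curves of $Z$, which only re-expands rational functions. Finally we pass from $\cZ$ to $W$ over the points of $Z$ by two tilts. The maximality in the first step makes the last step converge.

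\subsection{Relation to other work}

Wall-crossing was applied to Conjecture \ref{conj:crc} by Calabrese \cite{Ca} and Bryan--Steinberg \cite{BS}. Our second step follows the strategy of \cite{BCR}, including their lexicographic slope, and extends it to higher rank and to refined invariants. The Behrend function identities needed in the quasi-projective case are left open in \cite{BCR}, and we prove them in Section \ref{sec:behrend}. For compactly supported complexes on open varieties, see \cite{KaPS}.

Beyond the hard-Lefschetz condition, the closest earlier result is due to Toda \cite{T1}. He compared rank one stable pair invariants at a $\frac13(1,1,1)$ singularity, with corrections from sheaves on $\bP^2$. For smooth projective threefolds, the higher rank DT/PT correspondence and rationality are in \cite{T2}, and a motivic DT/PT correspondence is in \cite{Ch}. Corrections for classes which are not multi-regular appear in the vertex formulas of \cite{BCY,Lin}.

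Our changes of variables are wall-crossing automorphisms of Kontsevich--Soibelman \cite{KS} and Joyce--Song \cite{JS}. Sums of translates of a potential, such as $\hDT(W)$, occur as tau functions of cluster integrable systems, for example in \cite{BDT}. The two tilts are modeled on \cite{JMS,Lo}, and the hearts $\cB_t$ below on \cite{BM}.

For $\cZ=[\bC^3/G]$, tautological bundles on all projective crepant resolutions come from the theorems of Craw--Ishii \cite{CI} and Yamagishi \cite{Ya}. Our global construction does not use them, and is analogous to Amiot's fundamental domain \cite{Am}. Case (III), and only that case, relies on the recent proofs of the integral identity \cite{Bu,De,KPS}.

\subsection{Plan of the paper}

Section \ref{sec:dt} defines the potentials and states the correspondence. Section \ref{sec:mckay} constructs the equivalence, and Section \ref{sec:wc} proves the wall-crossing formula that we use. We apply it along curves in Section \ref{sec:curves} and over points in Section \ref{sec:points}.

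\section{Donaldson-Thomas theory}\label{sec:dt}

\subsection{General theory}

Throughout, $\cZ$ is a connected, smooth, separated Deligne-Mumford stack of dimension three over $\bC$, with generically trivial isotropy, trivial canonical bundle and quasi-projective coarse space $g:\cZ\to Z$. The crepant resolution $\pi:W\to Z$ is a projective morphism. The smooth locus $Z^\circ$ of $Z$ is open in both $\cZ$ and $W$, and $X$ denotes either of these two spaces.

Choose a smooth compactification of $\cZ$ with projective coarse space, and a generating bundle $\cV$ on it having $\cO$ as a summand \cite{Kr}. Let $A$ be the eighth power of a very ample line bundle on that coarse space. Fix an ample divisor $H$ on $W$. In Section \ref{sec:mckay} we use $H$ to construct the following equivalence.

\begin{theorem}\label{thm:mckay}
There is a $Z$-linear equivalence $D^b(W)\cong D^b(\cZ)$ which commutes with restriction to open subsets of $Z$ and is the identity over $Z^\circ$. It matches the structure sheaves and takes vector bundles on $\cZ$ to vector bundles on $W$. Over an open set where the fibers of $\pi$ have dimension at most $k$,
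\begin{equation}\label{eqn:amplitude}
D_\cZ^{\le0}\subseteq D_W^{\le0}\subseteq D_\cZ^{\le k}.
\end{equation}
\end{theorem}

We identify the two categories, and write $\cH^i_X$ for cohomology sheaves on $X$. For $i=0,1$, let $\cC_i$ consist of the objects whose support in $Z$ is compact of dimension at most $i$. The numerical classes of $\cC_0$ and $\cC_1$ form lattices $N_0\subseteq N$. The Euler pairing $\chi$ is defined, and antisymmetric, when one argument has compact support. For $\gamma\in N$ set
\[
\partial\gamma=\gamma\otimes A-\gamma\in N_0,\qquad d(\gamma)=\chi(\cV,\gamma),\qquad r(\gamma)=d(\partial\gamma),\qquad\theta(\gamma)=H\cdot\ch_2(\gamma),
\]
where $\ch$ is taken on $W$. A \emph{period} is a class $b=\partial G$ with $G\in\cC_1$ a one-dimensional sheaf on $\cZ$. It is twice the class of a nonzero zero-dimensional sheaf, so $d(b)>0$. It also satisfies $\chi(b,N_0)=0$.

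\subsection{The potentials}\label{sec:potentials}

We fix a nonempty set $\cR$ of reflexive sheaves on $\cZ$ and a scalar $y$, according to the case of the Main Theorem.
\begin{enumerate}[(I)]
\item $\cR=\{L\}$ for a line bundle $L$, and $y=-1$.
\item $\cR$ consists of the $A$-slope stable reflexive sheaves of a given positive rank and determinant, and $y=-1$.
\item $\cR$ consists of the corresponding semistable sheaves, and $y=\bL^{1/2}$.
\end{enumerate}
In (I) and (II) our coefficients lie in $\bQ$. In (III) they lie in the Grothendieck ring of monodromic mixed Hodge structures, with $\bL$ and all $\bL^n-1$ inverted.

An \emph{$\cR$-object} is a complex $E$ which is isomorphic to $R[1]$, for some $R\in\cR$, away from a compact subset of $Z$ of dimension at most one. A torsion-free sheaf $I$ on $X$ is an \emph{$\cR$-sheaf} if $I[1]$ is an $\cR$-object.

In (I), the $\cR$-sheaves on $\cZ$ are the $I_C\otimes L$, and those on $W$ are the $I_C\otimes L(D)$. Here $C$ is compact of dimension at most one, and $D$ is an integral combination of compact exceptional divisors. In (II) and (III), the $\cR$-sheaves on $W$ are the slope (semi)stable sheaves for $\pi^*A$ which have the given rank and determinant over $Z^\circ$.

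Put $\Gamma=N\oplus K(\cZ)$. Extend $\chi$ to $\Gamma$ by declaring $K(\cZ)$ isotropic, and extend $d,r,\theta$ by zero on $K(\cZ)$. We use variables $q^e$, $e\in\Gamma$, with
\[
q^eq^{e'}=y^{\chi(e,e')}q^{e+e'}.
\]
They commute when $y=-1$.

Fix $R_0\in\cR$. An $\cR$-object $E$ has a class $[E]=\gamma-[R_0]\in\Gamma$, which is additive under extension by $\cC_1$. In (II) and (III), $\gamma\in N$ is the difference of the numerical classes of $E$ and $R_0[1]$. In (I), the torsion-free quotient of $\cH^{-1}_\cZ(E)$ is some $I_C\otimes L$, and $\gamma$ is $[\cO_C\otimes L]$ plus the alternating sum of the torsion subsheaves of the $\cH^i_\cZ(E)$. We define
\[
\hDT(X)=\sum_eDT_e(X)\,q^e,
\]
where $DT_e(X)$ counts the $\cR$-sheaves $I$ on $X$ with $[I[1]]=e$, in the following sense.

In (I) and (II), it is the Euler characteristic of their moduli space weighted by the Behrend function $\nu$ \cite{Be}. In (I) the moduli space is the Hilbert scheme of the curves $C$. So $\hDT(W)$ is then a sum over $D$ of translates of the usual potential.

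In (III), let $\fM$ be the stack of objects of $D^b(W)$ without negative self-extensions. It is $(-1)$-shifted symplectic \cite{PTVV}. We fix orientation data on the stack of all perfect complexes, compatible with exact triangles \cite{JU}, and use it for both spaces. It gives a monodromic mixed Hodge module $\varphi$ of vanishing cycles on $\fM$ \cite{BBBJ}. The count of a finite type substack is the class of its compactly supported cohomology with coefficients in $\varphi$.

\subsection{The change of variables}

Let $\lambda=(\lambda_1,\dots,\lambda_k)$ be rational linear functions on $N$. A subset of finitely many cosets of $N$ is \emph{$\lambda$-admissible} if, for all $M$ and $j$:
\begin{itemize}
\item $\lambda_j$ is bounded below on the part where $\lambda_1,\dots,\lambda_{j-1}\le M$, and
\item the part where $\lambda_1,\dots,\lambda_k\le M$ is finite.
\end{itemize}
The series with admissible support form a ring $\Lambda_\lambda$ of iterated Laurent series. A family of objects is admissible if its set of classes is, and the objects of each class are bounded. We put
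\[
\Lambda_\cZ=\Lambda_{(r,d)},\qquad\Lambda_W=\Lambda_{(r,\theta,d)}.
\]

\begin{definition}\label{def:wall}
A \emph{$\lambda$-wall} is a constructible, $\lambda$-admissible subcategory $\cE\subseteq\cC_1$ of a shift of some $\Coh X$, closed under extensions and summands, on whose nonzero objects $\lambda$ is lexicographically positive. It defines an automorphism $\sigma(\cE)$ of $\Lambda_\lambda$. In (III), this is conjugation $f\mapsto a_\cE fa_\cE^{-1}$ by the series $a_\cE$ counting all objects of $\cE$. In (I) and (II), it is $\exp(\delta)$ for the derivation
\[
\delta(q^e)=\sum_cj_c\,\chi(c,e)\,q^cq^e.
\]
Here $j_c$ is the $\nu$-weighted Euler characteristic of the class $c$ part of $(\bL-1)\log1_\cE$ in the motivic Hall algebra (see Section \ref{sec:behrend}).
\end{definition}

Let $\cU_*\subseteq\cC_0$ be the extension closure of $D^{\le0}_\cZ\cap\cC_0$ and $D^{\le-1}_W\cap\cC_0$. Set
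\[
\cE_\cZ=\cC_0\cap\Coh\cZ,\qquad\cE'=\cU_*\cap(\Coh\cZ)[-1],\qquad\cE_W=\cU_*\cap\Coh W.
\]
The first is an $(r,d)$-wall. The other two are $(r,\theta,d)$-walls by Proposition \ref{prop:walls}. The changes of variables are
\[
\sigma_\cZ=\sigma(\cE_\cZ),\qquad\sigma_W=\sigma(\cE_W)\circ\sigma(\cE')^{-1}.
\]

\subsection{The crepant resolution correspondence}

A \emph{curve class} is a coset $\beta$ of $N_0$. A \emph{rational function} on $\beta$ is an expression $h^{-1}f$, where $f$ is a finite sum supported on $\beta$, and $h$ is a product of factors $1-y^kq^b$ with $k\in\bZ$ and $b$ a period. These factors commute with each other and are invertible in $\Lambda_\cZ$ and in $\Lambda_W$. So a rational function has an expansion in each ring.

\begin{theorem}\label{thm:main}
In each of the cases (I), (II), (III) there are rational functions $P_\beta$ such that, for $P=\sum_\beta P_\beta$,
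\[
\hDT(\cZ)=\sigma_\cZ(P)\ \text{ in }\Lambda_\cZ,\qquad\hDT(W)=\sigma_W(P)\ \text{ in }\Lambda_W.
\]
In rank one, the expansion of $P$ in $\Lambda_\cZ$ counts the stable pairs on $\cZ$.
\end{theorem}

In case (I), let $\hDT_0(X)$ be the part of the potential with $\gamma\in N_0$, and put $\tau_X(L)=q^{[L]}\hDT_0(X)$.

\begin{corollary}\label{cor:explicit}
In (I) and (II) we have $\sigma_X(q^e)=u_X(e)q^e$, where $u_X$ is multiplicative and $u_X(e)$ depends only on the function $\chi(-,e)$ on $N_0$. For every line bundle $L$ on $\cZ$,
\[
u_X(-[L])=\tau_X(L).
\]
So if line bundles generate $K(\cZ)$, as they do for toric $\cZ$, every $u_X(e)$ is a Laurent monomial in the curve counting series $\tau_X(L)$.
\end{corollary}

\begin{proof}
The ring automorphism $\sigma_X$ preserves curve classes, and it fixes $q^e$ if $\chi(N_0,e)=0$. This gives the first claim. The only stable pair with $\gamma\in N_0$ is the rigid object $L[1]$. In that curve class the theorem reads $\hDT_0(X)=\sigma_X(q^{-[L]})$.
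\end{proof}

\begin{corollary}\label{cor:hl}
Conjecture \ref{conj:crc} holds, as an identity of rational functions, for every quasi-projective hard-Lefschetz $\cZ$ and every projective crepant resolution.
\end{corollary}

\begin{proof}
Take $L=\cO$. The fibers of $\pi$ have dimension at most one, and the multi-regular classes are the classes of dimension at most one on $W$ \cite{BCR,BCY}. They include $N_0$, and $\chi$ vanishes on them. So $u_X(\gamma)=1$ for multi-regular $\gamma$.

A term of $\hDT(W)$ with $D\neq0$ is not multi-regular, because $D$ has nonzero degree on some contracted curve by the negativity lemma. Hence the multi-regular parts of the two identities say that both sides of the conjecture are expansions of the multi-regular part of $q^{[\cO]}P$. Our variables differ from the usual ones by the sign $(-1)^{\chi(\cO,\gamma)}$ on both sides.
\end{proof}

\begin{example}
The proof of (I) also applies to unweighted Euler characteristics, with $\nu=1$ and $y=1$. We illustrate that version. Let $\cZ$ be the total space of $\cO(-2)^{\oplus2}$ over $\bP(1,3)$, which has one $\frac13(1,1,1)$ point. Let $q_0,q_1,q_2$ index its skyscraper sheaves, let $q=q_0q_1q_2$, and let $v$ index the zero section. The stable pair series in degree one is $v(1+q_2+q_1q_2)/(1-q)^2$. By Corollary \ref{cor:explicit}, the degree one part of $\hDT(X)/\hDT_0(X)$ is
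\[
\frac{v}{(1-q)^2}\cdot\frac{\tau_1^3+q_2\tau_0^3+q_1q_2\tau_2^3}{\tau_0\tau_1\tau_2},
\]
where $\tau_i=\tau_X(L_i)$ and $L_i$ has weight $i$ at the orbifold point.

On $W$, the $L_i$ have degrees $0,-1,1$ on the exceptional plane. Put $a=q_1$, $b=q_2^{-1}$ and $w=3/(1-q)^2$. Up to a common power of the MacMahon function and terms with $\theta>\theta(ab)$,
\[
\tau_0=1+qw\,ab,\qquad\tau_1=1+a+w\,ab,\qquad\tau_2=1+b+q^2w\,ab.
\]
The formula gives $vq_2(1-q)^{-2}(1+2ab+\cdots)$. The coefficient $2$ is the Euler characteristic of the pencil of lines which meet the proper transform of the zero section.
\end{example}

\section{The McKay equivalence}\label{sec:mckay}

\subsection{Modifications}

For classes supported on finitely many fibers of $\pi$, put $\theta_t=H\cdot\ch_2+tH^2\cdot\ch_1$, so that $\theta_0=\theta$. A \emph{modification} of a torsion-free sheaf $I$ on $W$ is a torsion-free sheaf $I'$ identified with $I$ outside finitely many fibers.

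\begin{lemma}\label{lem:hodge}
Fix $I$. The numbers $\theta_t(I'-I)$, for $0\le t\le1$, are bounded above. On the modifications for which one of them is nonnegative, $\ch_1(I'-I)$ takes finitely many values. In particular, an increasing chain of modifications with $\theta(I'-I)\ge0$ terminates.
\end{lemma}

\begin{proof}
A full flag in the generic fiber filters every modification by torsion-free sheaves of rank one. Let $I_C\otimes M$ and $I_{C'}\otimes M(D)$ be corresponding factors of $I$ and $I'$. Then $D$ is a combination of the finitely many divisors contracted to points. These factors contribute
\[
\tfrac12H\cdot D^2+H\cdot D\cdot c_1(M)+tH^2\cdot D-H\cdot([C']-[C])
\]
to $\theta_t(I'-I)$. The last term is at most the degree of the contracted part of the cycle $[C]$. The form $H\cdot D^2$ is negative definite, since $D$ cuts out a contractible configuration of curves on a general very ample surface. This proves the first two claims. In an increasing chain, $\ch_1$ therefore stabilizes, and from then on the sheaves have the same reflexive hull.
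\end{proof}

Among the sheaves on $W$ supported on finitely many fibers, let $\cT_t$ consist of those whose quotients all have $\theta_t\ge0$. Let $\cF_t$ consist of those whose nonzero subsheaves all have $\theta_t<0$. By slope stability this is a torsion pair, and the sheaves in $\cF_t$ are pure of dimension two. The tilt $\cB_t=\langle\cF_t[1],\cT_t\rangle$ is a heart in $\cC_0$, on which $\theta_t\ge0$.

\begin{proposition}\label{prop:hearts}
For the equivalence of Theorem \ref{thm:mckay} and small $\epsilon>0$, both $\cB_0$ and $\cB_\epsilon$ lie in $D_\cZ^{[0,1]}$.
\end{proposition}

We use the following fact \cite[Lemma 1.1.2]{Po}. If hearts of bounded t-structures satisfy $\cB\subseteq\langle\cA,\cA[-1]\rangle$, then $(\cB\cap\cA,\cB\cap\cA[-1])$ is a torsion pair in $\cB$, and $(\cA\cap\cB[1],\cA\cap\cB)$ is one in $\cA$.

\subsection{The tilting bundle}

\begin{proof}[Proof of Theorem \ref{thm:mckay} and Proposition \ref{prop:hearts}]
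Put $\fA=g_*\mathcal{E}nd(\cV)$. This algebra is Cohen--Macaulay over $\cO_Z$, and $\Coh\cZ$ is its category of coherent modules. By \cite{BKR,CT}, the McKay resolution carries a vector bundle $\cW^\circ$ which agrees with $\cV$ over $Z^\circ$ and whose derived endomorphism algebra over $Z$ is $\fA$. The summand $\cO$ of $\cV$ extends to a summand $\cO$ of $\cW^\circ$.

Any two crepant resolutions agree over the points of codimension two. So we may regard $\cW^\circ$ as a bundle on the open set $j:\pi^{-1}(Z\setminus\Sigma)\to W$, where $\Sigma$ is finite and contains all points with two-dimensional fibers.

\emph{The extension.} The torsion-free coherent extensions of $\cW^\circ$ are subsheaves of $j_*\cW^\circ$, and they are modifications of each other. By Lemma \ref{lem:hodge}, $\theta$ attains a maximum on them. Since $\theta$ is additive, the sum and intersection of two maximizers are maximizers. By the same lemma there is then a largest maximizer $\cW$.

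It is also the largest maximizer of $\theta_\epsilon$. Indeed, suppose $\theta_\epsilon(\cW'-\cW)\ge0$. The lemma bounds $\ch_1(\cW'-\cW)$ independently of $\epsilon$, and $\theta$ takes discrete values. So for small $\epsilon$ we get $\theta(\cW'-\cW)=0$. Then $\cW'\subseteq\cW$ and $\theta_\epsilon(\cW'-\cW)\le0$.

For $t\in\{0,\epsilon\}$ we claim that
\begin{equation}\label{eqn:vanishing}
\Hom(\cW,\cF_t)=0,\qquad\Ext^1(\cT_t,\cW)=0.
\end{equation}
Away from $\Sigma$ this holds because the fibers have dimension at most one and $\cW$ is locally free. Over $\Sigma$, the kernel of a nonzero map to $\cF_t$ would have larger $\theta_t$ than $\cW$. An extension of $T\in\cT_t$ by $\cW$, taken modulo torsion, is a maximizer containing $\cW$. It therefore equals $\cW$, and the extension splits.

\emph{Its endomorphisms.} Let $K=R\pi_*R\mathcal{H}om(\cW,\cW)$. The local cohomology sheaves of $\cW$ along $\pi^{-1}(\Sigma)$ begin in degree one, with $j_*\cW^\circ/\cW$. By maximality this is a union of sheaves in $\cF_0$. So \eqref{eqn:vanishing} gives $H^i_p(K)=0$ for $i\le1$ and $p\in\Sigma$.

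It follows that $\cH^0(K)=\fA$, and that $\cH^1(K)_p$ embeds in $H^1$ of $\fA$ on the punctured spectrum at $p$. That group is $H^2_p(\fA)=0$. Since $\pi$ is crepant, $K$ is self-dual by Grothendieck duality. Local duality then turns the vanishing of $H^i_p(K)$ for $i\le1$ into that of $\cH^i(K)_p$ for $i\ge2$. Hence $K=\fA$.

\emph{The equivalence.} Let $\Phi=R\pi_*R\mathcal{H}om(\cW,-)$, with left adjoint $\Psi=-\otimes^L_\fA\cW$. Locally $\fA$ has finite global dimension, so $K=\fA$ makes $\Psi$ fully faithful. We now argue as in \cite{BKR}. For $x\in W$, the cone of $\Psi\Phi\cO_x\to\cO_x$ has compact support and is right orthogonal to the image of $\Psi$. By Serre duality it is also left orthogonal, so the triangle splits. As $\cO_x$ is indecomposable and $\Phi\cO_x\ne0$, it lies in the image. Thus the image has zero orthogonal, and $\Psi$ is an equivalence.

By \eqref{eqn:vanishing} and Serre duality, $\Ext^i(\cW,G)$ can be nonzero only for $i=0,1$ if $G\in\cT_t$, and only for $i=1,2$ if $G\in\cF_t$. This is Proposition \ref{prop:hearts}.

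\emph{Local freeness.} A nonzero subobject of $\cO_x$ in $\cB_0$ is a sheaf in $\cT_0$ which surjects onto $\cO_x$ with kernel in $\cF_0$. That kernel has $\theta\ge0$, so it vanishes. Hence $\cO_x$ is simple in $\cB_0$, and it lies in $\Coh\cZ$ or in $(\Coh\cZ)[-1]$. Since $\Hom(\cW,\cO_x)\neq0$, it lies in $\Coh\cZ$. So $\Ext^{>0}(\cW,\cO_x)=0$, and $\cW$ is locally free.

This gives \eqref{eqn:amplitude}. It also gives the claim on vector bundles, which locally on $Z$ are summands of sums of copies of $\cV$. Finally, $\Psi\cO_\cZ$ is the largest maximizer among the extensions of $\cO$. This is $\cO_W$, by the formula in the proof of Lemma \ref{lem:hodge}.
\end{proof}

If $\cZ$ is hard-Lefschetz and $W$ is the McKay resolution, we may take $\Sigma=\emptyset$, and we recover the usual equivalence.

\section{Wall-crossing}\label{sec:wc}

\subsection{Integration}\label{sec:behrend}

In all three cases, let $\fM$ be the stack of compactly supported objects without negative self-extensions. Let $\fN$ be the corresponding stack of complexes on $W$ with fixed determinant, with one piece for each determinant of an $\cR$-object. In (I) we require the complexes to be shifted line bundles outside a compact set. In (II) and (III), $\fN$ is a $\bC^*$-torsor over an open part of $\fM$.

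\begin{proposition}\label{prop:behrend}
Let $G\in\cC_1$, and let $E$ be an $\cR$-object such that $G\oplus E$ has no negative self-extensions. Then
\begin{gather*}
\nu_\fN(G\oplus E)=(-1)^{\chi(G,E)}\nu_\fM(G)\,\nu_\fN(E),\\
\int_{\bP\Ext^1(E,G)}\nu_\fN-\int_{\bP\Ext^1(G,E)}\nu_\fN=\big(\ext^1(E,G)-\ext^1(G,E)\big)\,\nu_\fN(G\oplus E),
\end{gather*}
where the integrals are weighted Euler characteristics. In (I), $\nu_\fN$ restricts to the Behrend functions of the Hilbert schemes of $\cZ$ and $W$.
\end{proposition}

\begin{proof}
In the projective cases this is \cite[Theorem 2.6]{T2}. That proof uses only that the stack is d-critical with affine stabilizers. It produces a critical chart at $G\oplus E$ which is equivariant for the scaling of $G$, and applies the Milnor fiber computation of \cite[Section 10]{JS}. In (I) the fixed locus of this scaling is a chart for $\fM\times\fN$, since the determinant of $G$ can be absorbed by twisting the rank one summand. So it suffices to show that $\fN$ is d-critical.

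Choose a smooth projective $\overline W\supseteq W$ and an effective divisor $B=\{s=0\}$ with support $\overline W\setminus W$, such that the volume form extends to a section of $K_{\overline W}(B)$. Consider the double
\[
\widehat W=\{t^2=s^2\}\subset\mathrm{Tot}\,\cO(B).
\]
It is projective and contains $W$ as the open set $t=s\ne0$. Its dualizing sheaf is the pullback of $K_{\overline W}(B)$. So the volume form gives a map $R\Gamma(\widehat W,\cO)\to\bC[-3]$. Integration along this map \cite[Section 2.1]{PTVV} needs no nondegeneracy, and yields a closed $2$-form of degree $-1$ on the derived stack of perfect complexes on $\widehat W$.

Restrict the form to the rank one complexes $I$ with trivialized determinant which are line bundles near $\widehat W\setminus W$. The tangent complex is $R\Gamma(R\mathcal{H}om(I,I)_0)[1]$. The trace-free complex is supported on a compact subset of $W$, where the volume form does not vanish. So the $2$-form is nondegenerate by Serre duality. After a shift and a twist, extension by $\cO$ identifies each piece of $\fN$ with an open substack of the truncation. Hence $\fN$ is d-critical \cite{BBBJ}.

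Behrend functions depend only on complete local rings, so for the last claim we compare deformations over Artinian bases. A flat deformation of an ideal sheaf with trivialized determinant embeds in $\cO$, by Hartogs' theorem, with flat cokernel. Fixing the determinant on $X$ is the same as fixing it on $Z^\circ$, because $H^i(X,\cO)=H^i(Z,\cO)\to H^i(Z^\circ,\cO)$ is bijective for $i=0$ and injective for $i=1$.
\end{proof}

The determinant of an object of $\cC_1$ is given by an exceptional divisor, which is locally constant in reduced families. So we have Hall products of stacks over $\fM$ and $\fN$, as in \cite{Br,T2}, with the subobject written first. Write $1_\cP$ for the class of a constructible admissible family $\cP$, and $P(\cP)$ for its generating series. The weights are $\nu_\fN$ in (I) and (II), and $\varphi$ in (III).

\begin{lemma}\label{lem:integration}
Let $\cE$ be a wall, and let $\cP,\cP'$ be constructible admissible families of $\cR$-objects in $\fN$, with no negative extensions to or from $\cE$. In (I) and (II), suppose that their endomorphisms are multiplications by functions. If $1_\cE*1_{\cP'}=1_\cP*1_\cE$, then $P(\cP)=\sigma(\cE)P(\cP')$.
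\end{lemma}

\begin{proof}
In (III) we use the integral identity conjectured in \cite{KS}. It is proved in \cite{De}; see also \cite{Bu,KPS}. It says that the compactly supported pushforward of $\varphi$, from the stack of triangles $G\to E'\to E$ to the stack of pairs $(G,E)$, has class $y^{\chi(G,E)}\varphi\boxtimes\varphi$. Hence $a_\cE P(\cP')=P(\cP)a_\cE$.

In (I) and (II), call an element regular if it is a combination of varieties with coefficients in $\bQ(\bL)$ having no pole at $\bL=1$. The elements $1_\cP$ and $1_{\cP'}$ are regular. So is $(\bL-1)\log1_\cE$, by Joyce's no-poles theorem, since $\cE$ is closed under extensions and summands (\cite[Theorem 8.7]{Jo}, \cite{BR}, \cite[Section 6]{BCR}). By \cite[Section 5]{Br}, Proposition \ref{prop:behrend} implies that the commutator with $\log1_\cE$ preserves regular elements and acts on their series as $\delta$. Now use $1_\cP=\exp(\operatorname{ad}\log1_\cE)\,1_{\cP'}$.
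\end{proof}

\subsection{Pairs}

Let $\cG_1$ be the set of all $\cR$-objects. Let $\cG_0$ consist of those which, outside finitely many fibers, are of the form $I[1]$ with $I$ torsion-free on $W$. Each $\cG_i$ is closed under extension by $\cC_i$. For an aisle $\cU\subseteq\cC_i$, with right orthogonal $\cU^\perp\subseteq\cC_i$, put
\[
\cP(\cU)=\{E\in\cG_i:\Hom(\cU,E)=0=\Hom(E,\cU^\perp)\},
\]
and write $P(\cU)$ for its series. A torsion class $T\subseteq\cC_i\cap\Coh X$ gives the aisle of all $K\in\cC_i\cap D_X^{\le0}$ with $\cH^0_X(K)\in T$. We need three types of such aisles:
\begin{enumerate}[(a)]
\item $X=\cZ$, $i=1$, and any $T$;
\item $X=W$, $i=0$, and $\theta\ge0$ on $T$;
\item $X=\cZ$, $i=0$, and $T=\cE_\cZ$.
\end{enumerate}
In types (a) and (b), the pairs for $T=0$ are the shifted $\cR$-sheaves on $X$.

Let $\cA_X$ be the heart consisting of the complexes in degrees $-1,0$ with $\cH^{-1}_X$ torsion-free and $\cH_X^0$ torsion. The torsion sheaves form a Serre subcategory of $\cA_X$.

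\begin{lemma}\label{lem:truncation}
Let $E\in\cG_i$. In each type there is a triangle $E^-\to E\to V$ with $V\in\cU^\perp$ and $\Hom(E^-,\cU^\perp)=0$. In types (a) and (b) there is also a triangle $U\to E\to E^+$ with $U\in\cU$ and $\Hom(\cU,E^+)=0$.
\end{lemma}

\begin{proof}
In (a) and (b), the standard truncation $\tau_{\ge0}E$ on $X$ lies in $\cC_i$, and we take $V$ to be its truncation in $\cU^\perp$. In (c) we take $V=\tau_{\ge1}E$, which lies in $\cC_0$ by \eqref{eqn:amplitude}.

For the second triangle we may replace $E$ by $\tau_{\le0}E$. We may also remove $\tau_{\le-2}E$ and the torsion in degree $-1$, which lie in $\cU$. So assume $E\in\cA_X$. If $E$ receives a nonzero map from $T$, divide by the image, which lies in $T$, and repeat. This gives exact sequences
\[
0\to\cH^{-1}(E_n)\to\cH^{-1}(E_{n+1})\to G_n\to\cH^0(E_n)\to\cH^0(E_{n+1})\to0
\]
with $0\neq G_n\in T$. The last map is eventually an isomorphism. From then on the $\cH^{-1}(E_n)$ form an increasing chain of torsion-free sheaves with quotients in $T$. In (a) they have the same reflexive hull, and in (b) Lemma \ref{lem:hodge} applies. So the process stops.
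\end{proof}

\begin{proposition}\label{prop:wc}
Let $\cU'[1]\subseteq\cU\subseteq\cU'$ be such aisles in $\cC_i$, with $\cU'$ of type (a) or (b). Suppose that $\cE=\cU'\cap\cU^\perp$ is a $\lambda$-wall, and that one of $\cP(\cU)$, $\cP(\cU')$ is constructible and $\lambda$-admissible. Then both are, and
\[
P(\cU)=\sigma(\cE)P(\cU')\quad\text{in }\Lambda_\lambda.
\]
\end{proposition}

\begin{proof}
Let $\cS$ consist of the $E\in\cG_i$ with $\Hom(\cU,E)=0=\Hom(E,\cU'^\perp)$. It contains both families and is closed under extension by $\cE$ on either side. There are no negative extensions between $\cE$ and $\cS$, because $\cE[1]\subseteq\cU$ and $\cE[-1]\subseteq\cU'^\perp$.

For $E\in\cS$, take the first triangle of Lemma \ref{lem:truncation} for $\cU$ and the second for $\cU'$. The long exact sequences of $\Hom$ show that $U,V\in\cE$, $E^-\in\cP(\cU)$ and $E^+\in\cP(\cU')$. By orthogonality these triangles are unique up to unique isomorphism. So $\cS$ is constructible and admissible. Each of the two families is the complement in $\cS$ of the extensions, in one order, of $\cS$ and nonzero objects of $\cE$. So both are constructible and admissible, and
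\[
1_\cE*1_{\cP(\cU')}=1_\cS=1_{\cP(\cU)}*1_\cE.
\]

Finally, let $E$ be a pair for either aisle, and let $k\le0$. A map $E\to E[k]$ which vanishes outside the support of an object of $\cC_i$ factors through some $K\in\cC_i$. It then factors through the part of $K$ in the aisle, so it is zero. Outside a suitable such support, $E$ is a shifted torsion-free sheaf. Hence $E$ has no negative self-extensions, and its endomorphisms embed in those of a member of $\cR$. Lemma \ref{lem:integration} now applies.
\end{proof}

\section{Crossing along curves}\label{sec:curves}

In this section, sheaves are on $\cZ$ unless we say otherwise. We write $\cP(T)$ and $P(T)$ for the aisle of type (a) given by $T$.

\subsection{Short objects}

Call an $\cR$-object $E$ \emph{short} if it is locally a complex of vector bundles on $\cZ$ in degrees $-2,-1,0$. By Serre duality, this is equivalent to
\begin{equation}\label{eqn:short}
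\Hom(D_\cZ^{\le0}\cap\cC_0,E)=0=\Hom(E,D_\cZ^{\ge1}\cap\cC_0).
\end{equation}
A short object lies in $\cA_\cZ$. Indeed, its first differential is injective, with a cokernel which has projective dimension at most one and is locally free in codimension one. That cokernel is therefore torsion-free.

The duality $\bD=R\mathcal{H}om(-,\cO_\cZ)[2]$ preserves pure one-dimensional sheaves. It also preserves short objects, if $\cR$ is replaced by the set of duals. Put
\[
Q_E=\cH^0_\cZ(E),\qquad S_E=\bD\big(Q_{\bD E}/\text{zero-dimensional torsion}\big).
\]
Then $\Hom(G,E)=\Hom(G,S_E)$ and $\Hom(E,G)=\Hom(Q_E,G)$ for sheaves $G\in\cC_1$. So for a torsion pair $(T,F)$ with $\cE_\cZ\subseteq T$,
\begin{equation}\label{eqn:pairs}
\cP(T)=\{E\text{ short}:S_E\in F,\ Q_E\in T\}.
\end{equation}
In rank one, $\cP(\cE_\cZ)$ consists of the stable pairs \cite{BCR}.

\subsection{Slopes and boundedness}

Let $\vartheta$ be either $\theta$ or $0$. For a one-dimensional sheaf $G\in\cC_1$, put
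\[
\zeta(G)=-\vartheta(\partial G)/r(G),\qquad\mu(G)=d(G)/r(G).
\]
Twisting by $A$ fixes $\zeta$ and adds $1$ to $\mu$. When $r$ is bounded, $\partial G$ and $\zeta(G)$ take finitely many values. As in \cite{BCR}, the lexicographic slope $(\zeta,\mu)$ has Harder--Narasimhan filtrations, with zero-dimensional sheaves of infinite slope.

For $z\in\bQ$ and $n\in\bZ\cup\{\pm\infty\}$, let $T_{z,n}$ consist of the sheaves with all slopes $>(z,n)$, and $F_{z,n}$ of those with all slopes $\le(z,n)$. Put
\[
\cE_n=T_{z,n}\cap F_{z,n+1}=\cE_0\otimes A^n,\qquad\ell=\vartheta+zd.
\]

We will use that a complex variety covered by countably many constructible subsets is covered by finitely many of them. In particular, a subset is constructible if it and its complement are countable unions of constructible sets.

\begin{lemma}\label{lem:constructible}
The classes $T_{z,n}$ and $F_{z,n}$ are constructible. Hence so are $\cE_n$ and $\cP(T_{z,n})$.
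\end{lemma}

\begin{proof}
A general pencil in $|A|$ makes a pure sheaf $G$ into a flat family of zero-dimensional sheaves of class $\partial G$. The saturated subsheaves of $G$ correspond to the subsheaves of the generic fiber. So $G$ is $\zeta$-semistable if and only if its restriction to some member of $|A|$, containing no component of its support, is semistable for $-\vartheta/d$. This condition is constructible.

Within it, $(\zeta,\mu)$-semistability is constructible, because the saturated subsheaves of larger $\mu$ are bounded. Each class in the lemma, and its complement, is a union of Harder--Narasimhan strata, of which there are countably many.
\end{proof}

Recall the boundedness theorem \cite[Theorem 4.4]{La}. On a polarized projective scheme, consider pure sheaves whose maximal slope is bounded above and whose first two Hilbert coefficients are fixed. They are bounded if the remaining coefficients are bounded below. For reflexive sheaves on a normal variety, it suffices to bound the third coefficient. Applied to $g_*(\cV^\vee\otimes-)$ on the compactification, as in \cite{Ni}, this gives two facts.
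\begin{enumerate}
\item[(B1)] Pure one-dimensional sheaves with bounded $r$ and bounded Harder--Narasimhan slopes for $\mu$ form a bounded family.
\item[(B2)] The shifted $\cR$-sheaves on $\cZ$ are $(r,d)$-admissible. The same holds with $\cR$ and $\cV$ replaced by their duals.
\end{enumerate}
By (B2), $r$ is bounded below on short objects, and a bound on $r(E)$ bounds $r(Q_E)$ and $r(S_E)$.

\begin{lemma}\label{lem:bounded}
For $n\in\bZ$, the families $\cP(T_{z,n})$ and $\cE_n$ are $(r,\ell)$-admissible. The union of the $\cP(T_{z,n})$ over $0\le n\le\infty$ is $(r,\ell,d)$-admissible, and the union over $-\infty\le n\le0$ is $(r,\ell,-d)$-admissible. Only finitely many curve classes occur when $r$ is bounded.
\end{lemma}

\begin{proof}
Bound $r$ from above. Call $E$ \emph{central} if it is a pair for the torsion class of sheaves with positive $\mu$-slopes. We first show that central objects are bounded. We have $d(Q_E)\ge0$, so $d(E)$ is bounded below by (B2). If we use $\cV^\vee$ on the dual side, then $\bD$ preserves $r$ and reverses $d$, up to constants. The slopes of $S_E$ are nonpositive, so the same argument for $\bD E$ bounds $d(E)$ above. Then $\cH^{-1}(E)$ and $Q_E$ are bounded by (B2) and (B1), and so is $E$.

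By Lemma \ref{lem:truncation}, a short object $E$ has a filtration in $\cA_\cZ$ with factors $G^+$, a central object, and $G^-$. Here $G^+\subseteq S_E$ has positive $\mu$-slopes, and $G^-$ is a pure quotient of $Q_E$ with nonpositive $\mu$-slopes. A sheaf in $\cE_n$ has such a filtration without the middle factor.

Let $G_1\subset\dots\subset G_m=G^+$ be the Harder--Narasimhan filtration for $\mu$. Let $k_i$ be the integer part of $\mu(G_i/G_{i-1})$, and put $k_{m+1}=0$. By (B1), the twists $(G_i/G_{i-1})\otimes A^{-k_i}$ are bounded. Summation by parts gives
\[
\ell(G^+)=O(1)+\sum_i(k_i-k_{i+1})\,r(G_i)\,\big(z-\zeta(G_i)\big).
\]
If $G^+\in F_{z,\infty}$, every term is nonnegative, so $\ell(G^+)$ is bounded below. Now suppose $G^+\in F_{z,n}$ with $n\in\bZ$. For each $i$, either $z-\zeta(G_i)$ exceeds a positive constant, or $\zeta(G_i)=z$ and $k_i\le\mu(G_i)\le n$. So an upper bound on $\ell(G^+)$ bounds every $k_i-k_{i+1}$, and hence bounds $G^+$. In all cases $d(G^+)\ge0$, and an upper bound on $d(G^+)$ bounds $G^+$.

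The same computation with quotients applies to $G^-$. The number $\ell(G^-)$ is bounded below if $G^-\in T_{z,-\infty}$, and an upper bound on it bounds $G^-$ if $G^-\in T_{z,n}$ with $n\in\bZ$. In all cases $-d(G^-)\ge0$, and an upper bound on it bounds $G^-$.

These estimates give all the admissibility claims, since $F_{z,n}$ increases and $T_{z,n}$ decreases with $n$. The last claim holds because twisting by $A$ preserves the curve class of a sheaf.
\end{proof}

\subsection{Rationality}

\begin{proposition}\label{prop:recurrence}
For each curve class $\beta$ there is a product $h$ of factors $1-y^kq^b$, with $b$ a period, such that
\[
h\,P(T_{z,\infty})_\beta=h\,P(T_{z,-\infty})_\beta\in\Lambda_{(r,\ell)}.
\]
\end{proposition}

\begin{proof}
Put $P_n=P(T_{z,n})$. By the two lemmas and Proposition \ref{prop:wc}, we have $P_{n+1}=\sigma(\cE_n)P_n$ in $\Lambda_{(r,\ell)}$.

The invariants of $\cE_n$ in class $c+n\partial c$ equal those of $\cE_0$ in class $c$. This is clear for Behrend functions. In (III), tensoring by $A$ preserves the symplectic form, and we check that it preserves the orientation data. Isomorphism classes of orientation data form a torsor under the group of $\bZ/2$-torsors on the stack of perfect complexes which are additive in triangles. This group is a $K(W)$-module killed by $2$. If $a$ is the action of a line bundle, then $(a-1)^4=0$ on it. So for orientation data $o$,
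\[
a^8o-o=(a-1)^7(ao-o)=0.
\]
This suffices, because $A$ is an eighth power.

Consider sequences $(f_n)_{n\in\bZ}$ in $\Lambda_{(r,\ell)}$ supported on one curve class, and let $\mathsf s$ be the shift. Call a sequence \emph{recurrent} if it is killed by a product of operators $\mathsf s-y^kq^b$, with $b$ a period or zero. Call it \emph{strictly} recurrent if $b=0$ is not needed. Both properties are preserved by sums and by the following operations.
\begin{enumerate}[(i)]
\item Multiplication on either side by a fixed series supported on one curve class. This commutes with $q^b$ up to a power of $y$, since $\chi(b,N_0)=0$.
\item Multiplication by $n$, and the map $q^e\mapsto\chi(c,e)q^e$ for fixed $c$. Their commutators with the operators $\mathsf s-y^kq^b$ commute with all these operators. So the square of an annihilator is again an annihilator.
\item Multiplication by $(y^kq^b)^n$, with $b$ a period. This takes recurrent sequences to strictly recurrent ones.
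\end{enumerate}
Substitute $c+n\partial c$ in Definition \ref{def:wall}, and in (I) and (II) expand $c$ in a basis of $N$. Between two given curve classes, $\sigma(\cE_n)-1$ is then a finite sum of composites of these operations. Each composite involves (iii) and raises $r$.

By induction on $r(\beta)$, the sequence $(P_{n+1}-P_n)_\beta$ is strictly recurrent, and so $(P_n)_\beta$ is recurrent. Let $p(\mathsf s)$ kill the first sequence, with all $b\ne0$. Then $p(\mathsf s)$ takes the second to a constant sequence in $\Lambda_{(r,\ell)}$.

In a fixed class, the pairs for all $n$ lie in one bounded family by Lemma \ref{lem:bounded}. On it, the two conditions in \eqref{eqn:pairs} are constructible and monotone in $n$, so they stabilize. Thus $P_n$ converges coefficientwise to $P(T_{z,\pm\infty})$ as $n\to\pm\infty$. Take both limits and put $h=p(1)$.
\end{proof}

Let $T_*$ denote $T_{0,\infty}$ for $\vartheta=\theta$.

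\begin{corollary}\label{cor:rational}
The family $\cP(\cE_\cZ)$ is $(r,d)$-admissible, and $\cP(T_*)$ is $(r,\theta,d)$-admissible. In each curve class, their series are the expansions in $\Lambda_\cZ$ and $\Lambda_W$ of one rational function $P_\beta$.
\end{corollary}

\begin{proof}
Take $\vartheta=0$ and $z=0$. Then $T_{0,\infty}=\cE_\cZ$ and $\ell=0$. Lemma \ref{lem:bounded} gives the first claim. Proposition \ref{prop:recurrence} says that $hP(\cE_\cZ)_\beta$ is a finite sum, which defines $P_\beta$.

Now take $\vartheta=\theta$. The second claim is Lemma \ref{lem:bounded} for $z=0$. Let $z_1>\dots>z_m$ be the positive values of $\zeta$ on subquotients of $S_E$ and $Q_E$, for $E$ in $\beta$, and put $z_{m+1}=0$. In the class $\beta$ we have $\cP(\cE_\cZ)=\cP(T_{z_1,\infty})$ and $\cP(T_{z_i,-\infty})=\cP(T_{z_{i+1},\infty})$. By the proposition, $P(\cE_\cZ)_\beta-P(T_*)_\beta$ is killed by a product of factors $1-y^kq^b$. These factors are invertible in $\Lambda_W$, so $P(T_*)_\beta$ is the expansion of $P_\beta$ there.
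\end{proof}

\subsection{Comparison at generic points}

\begin{lemma}\label{lem:generic}
$\cP(T_*)$ is the family of pairs for the aisle $D^{\le0}_\cZ\cap\cC_0$ of type (c).
\end{lemma}

\begin{proof}
By \eqref{eqn:short}, the latter family consists of the short objects in $\cG_0$. For a short object $E$, membership in $\cG_0$ and membership in $\cP(T_*)$ are both conditions at the generic points $\eta$ of compact curves in $Z$. Localize at such an $\eta$, and consider objects supported over it. Now \eqref{eqn:amplitude} holds with $k=1$, so
\[
T_\eta=\Coh\cZ\cap(\Coh W)[1],\qquad F_\eta=\Coh\cZ\cap\Coh W
\]
is a torsion pair in $\Coh\cZ$.

For a sheaf $G\in\cC_1$ on $W$ we have $\theta(\partial G)=H\cdot A\cdot\ch_1(G)$. The contribution of $\eta$ to this number is nonnegative. It vanishes only if $G$ is finite over $\eta$, and then $G_\eta\in\Coh\cZ$. So $\zeta>0$ on $T_\eta$ and $\zeta\le0$ on $F_\eta$. Therefore $(T_\eta,F_\eta)$ is the localization of $(T_{0,\infty},F_{0,\infty})$.

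The object $E_\eta$ is a shifted torsion-free sheaf on $W$ if and only if it has no maps from $D_W^{\le-1}$ and no maps to $D_W^{\ge0}$, among objects supported over $\eta$. Since $E\in\cA_\cZ$, this means $\Hom(T_\eta,E_\eta)=0=\Hom(E_\eta,F_\eta)$. That is, $(S_E)_\eta\in F_\eta$ and $(Q_E)_\eta\in T_\eta$, as in \eqref{eqn:pairs}.
\end{proof}

\section{Crossing over points}\label{sec:points}

All aisles in this section lie in $\cC_0$. By \eqref{eqn:amplitude} with $k=2$,
\begin{equation}\label{eqn:sandwich}
D_W^{\le-1}\subseteq\cU_*\subseteq D_W^{\le0},\qquad D_\cZ^{\le0}\subseteq\cU_*\subseteq D_\cZ^{\le1}.
\end{equation}
Since $\cU_*$ is closed under extensions, it follows that $\cE_W$ is a torsion class on $W$ and that $\cU_*$ is its aisle. Likewise $\cE'[1]$ is a torsion class on $\cZ$.

\begin{proposition}\label{prop:walls}
The categories $\cE'$ and $\cE_W$ are $(r,\theta,d)$-walls. In particular, $\cU_*$ is of type (b).
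\end{proposition}

\begin{proof}
In a finite type family, the iterated extensions which make up $\cU_*$ form a countable union of constructible sets. So do the (shifted) sheaves which have a nonzero quotient in $\cU_*^\perp=D_W^{\ge0}\cap D_\cZ^{\ge1}$. Hence both categories are constructible.

We claim that their objects are iterated extensions of objects of two kinds:
\begin{enumerate}[(1)]
\item zero-dimensional sheaves on $\cZ$ with $\theta\ge0$;
\item objects $G[1]$ with $G\in\cF_\epsilon$.
\end{enumerate}
By Proposition \ref{prop:hearts}, $\cB_0\cap\Coh\cZ$ is a torsion class in $\cB_0$. So is $\cF_0[1]$. Their extension closure $\mathcal X$ is therefore closed under quotients in $\cB_0$. Hence the objects in nonpositive degrees for $\cB_0$ whose degree zero cohomology lies in $\mathcal X$ are closed under extensions. They include $D_\cZ^{\le0}$ and $D_W^{\le-1}$, and so they include $\cU_*$. The objects of $\cE'$ and $\cE_W$ also lie in nonnegative degrees for $\cB_0$. So they belong to $\mathcal X$.

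It remains to decompose $G[1]$ for $G\in\cF_0$. Take $G'\subseteq G$ with $G'\in\cT_\epsilon$ and $G/G'\in\cF_\epsilon$. Then $G'\in\cB_\epsilon$ and $G'[1]\in\cB_0$. Proposition \ref{prop:hearts} gives $G'\in D_\cZ^{[0,1]}\cap D_\cZ^{[1,2]}$. So $G'[1]$ is of kind (1), and the claim follows.

Both kinds have $r=0$. A nonzero object of kind (1) has $d>0$, and a bound on $d$ bounds it. A nonzero object of kind (2) has
\[
\theta(G[1])>\epsilon H^2\cdot\ch_1(G)>0.
\]
Suppose that $\theta(G[1])$ and $d(G[1])$ are at most $M$. Then $\ch_1(G)$ and $\theta(G)$ take finitely many values. So do the first two Hilbert coefficients of the pure sheaf $\cW^\vee\otimes G$. Its maximal slope is bounded above, because that of $G$ is. Its Euler characteristic is $d(G)\ge-M$. By \cite[Theorem 4.4]{La} these sheaves are bounded. So are the $G$, which are summands of $\cW\otimes\cW^\vee\otimes G$.

Now bound $\theta$ on an iterated extension of the two kinds. It has boundedly many factors with $\theta>0$, and $d$ is bounded below on these. Every other factor has $d\ge1$. So $d$ is bounded below, and an upper bound on $d$ bounds both the number of factors and each factor. This proves admissibility and positivity.
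\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Let $P$ be the series of rational functions from Corollary \ref{cor:rational}. Apply Proposition \ref{prop:wc} to the aisles of type (a) given by the torsion classes $0\subseteq\cE_\cZ$. This gives
\[
\hDT(\cZ)=\sigma(\cE_\cZ)P(\cE_\cZ)=\sigma_\cZ(P)\quad\text{in }\Lambda_\cZ.
\]

By \eqref{eqn:sandwich} and Proposition \ref{prop:walls}, the same proposition applies first to $D_\cZ^{\le0}\subseteq\cU_*$, with wall $\cE'$, and then to $D_W^{\le-1}\subseteq\cU_*$, with wall $\cE_W$. The initial admissibility is provided by Lemma \ref{lem:generic} and Corollary \ref{cor:rational}. We obtain, in $\Lambda_W$,
\[
P(T_*)=\sigma(\cE')P(\cU_*),\qquad\hDT(W)=\sigma(\cE_W)P(\cU_*).
\]
Since $P(T_*)$ is the expansion of $P$ in $\Lambda_W$, this gives $\hDT(W)=\sigma_W(P)$.
\end{proof}

\end{document}
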